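\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dH}{\,d\mathcal{H}^1}

\title[Vectorial minimizers with $(p,q)-$growth in the plane]{The sharp gap for $C^1$ regularity of\\ vectorial minimizers with $(p,q)-$growth\\ in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Vector-valued local minimizers of convex integrals with $(p,q)-$growth in $\R^2$ are shown to be $C^1$ when $q\le 3p$. For every $q>3p$, we construct a smooth integrand having a minimizer with unbounded gradient.
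\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The result}
Given an open set $\Omega\subset\R^2$ and an integer $m\ge 1$, we consider the functional
\[
\mathfrak{F}(u;\Omega')=\int_{\Omega'}F(Du)\,dx,\qquad u:\Omega\to\R^m,\quad \Omega'\Subset\Omega.
\]
We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$ and assume that $F\in C^2(\R^{m\times 2})$ satisfies the {\it $(p,q)-$growth condition}
\begin{equation}
\label{pq}
\lambda\,\jb{\xi}^{p-2}\,|\zeta|^2\le D^2F(\xi)[\zeta,\zeta]\le \Lambda\,\jb{\xi}^{q-2}\,|\zeta|^2,\qquad \xi,\zeta\in\R^{m\times 2},
\end{equation}
with $1<p\le q<\infty$ and $0<\lambda\le\Lambda$. No further structure is imposed. A map $u\in W^{1,p}_{\rm loc}(\Omega;\R^m)$ is a {\it local minimizer} if $F(Du)\in L^1_{\rm loc}(\Omega)$ and
\[
\mathfrak{F}(u;\Omega')\le\mathfrak{F}(u+\varphi;\Omega'),\qquad\mbox{ whenever }\Omega'\Subset\Omega\mbox{ and }\varphi\in W^{1,p}_0(\Omega';\R^m).
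\]

For $p=q=2$, a classical theorem of Morrey \cite{Mo} states that local minimizers are $C^1$. This is special to the plane: from dimension three on, vectorial minimizers can be singular \cite{SY,MS}. Condition \eqref{pq} with $p<q$ was introduced by Marcellini \cite{Ma}. In high dimension, a bound on $q/p$ is needed for regularity even when $m=1$, see \cite{Gi,Ma}. Those examples do not exist in the plane, which leaves the following question: {\it does Morrey's theorem hold for all $p$ and $q$, and if not, for which ones?}

To our knowledge, the best answer available for general integrands is due to Bildhauer and Fuchs \cite{BF}, who obtained $C^1$ regularity for $q<2p$. Wider ranges are known in two situations. Sch\"affner \cite{Sc2} proved Lipschitz bounds for $q<3p$ in the scalar case $m=1$. De Filippis, Koch and Kristensen \cite{DKK} removed the restriction on $q/p$ for a class of integrands whose Hessian is suitably controlled by their gradient. In the negative direction, Guerra and Tione \cite{GT} have recently found a singular planar minimizer for a smooth {\it polyconvex} integrand, but we know of no earlier example with a convex integrand satisfying \eqref{pq}. In this paper we determine the exact range of exponents.

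\begin{main}
Let $1<p\le q<\infty$.
\begin{enumerate}
\item[{\it i)}] Suppose that $q\le 3p$. For every $m\ge1$ and every $F$ satisfying \eqref{pq}, each local minimizer of $\mathfrak{F}$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega;\R^m)$ for all $0<\alpha<1$. It is $C^\infty$ if $F$ is.
\vskip.2cm
\item[{\it ii)}] Suppose that $q>3p$. There exist $F\in C^\infty(\R^{4\times 2})$ satisfying \eqref{pq} and $|F(\xi)|\le C\,\jb{\xi}^p$, and a local minimizer $u$ of $\mathfrak{F}$ in a disc centered at the origin, such that
\[
\lim_{x\to0}|Du(x)|=+\infty.
\]
\end{enumerate}
\end{main}

\begin{oss}
The singular minimizer is explicit. As a map with values in $\mathbb{C}^2$ of the complex variable $z$, it reads
\begin{equation}
\label{example}
u(z)=\left(t^a\,z,\ \kappa\,t^{a-1}\,\frac{z^2}{|z|}\right),\qquad t=\log\frac{1}{|z|},\quad a=\frac{2}{q-p},\quad \kappa=\frac{1}{1-a\,p}.
\end{equation}
With $p=2$, we obtain a smooth, uniformly convex integrand of quadratic growth having a non-Lipschitz minimizer in two dimensions. Thus the upper bound on the Hessian cannot be dropped from Morrey's theorem. Scalar minimizers of such integrands are locally Lipschitz in every dimension, by a result of Fonseca and Fusco \cite{FF}.
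\end{oss}

\begin{oss}[Dimension of the target]
Our example needs four components. We do not know whether singularities can occur for $q>3p$ when $m=2$ or $m=3$.
\end{oss}

\subsection{Method of proof}
The proof of {\it i)} starts from the argument by which Bousquet and Brasco \cite{BB} established the $C^1$ regularity of planar orthotropic $p-$harmonic functions. They build in turn on Santambrogio and Vespri \cite{SV} and on DiBenedetto and Vespri \cite{DV}. Let us recall the part of their argument that we use. A nonlinear function of the gradient is known to be in $W^{1,2}_{\rm loc}$. Since the dimension is two, at each scale
\begin{itemize}
\item[(A1)] either an annulus carries a definite amount of its Dirichlet integral;
\vskip.2cm
\item[(A2)] or this function is pointwise controlled on a whole circle.
\end{itemize}
The first case cannot occur too often, because the integral is finite. In the second case, a minimum principle transfers the control from the circle to the disc.

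For systems there is no minimum principle. What can still be transferred from a circle to the disc is an energy bound. If $\sigma=DF(Du)$ is the {\it stress}, with columns $\sigma_1$ and $\sigma_2$, then
\begin{equation}
\label{flux}
\sum_{k=1}^2\int_{B_r}D^2F(Du)[Du_{x_k},Du_{x_k}]\,dx\le\int_{\partial B_r}\big(\partial_\tau\sigma_1\cdot u_{x_2}-\partial_\tau\sigma_2\cdot u_{x_1}\big)\dH,
\end{equation}
where only the tangential derivative $\partial_\tau$ appears on the right. Let $\mathcal{E}(t)$ be the left-hand side for $r=e^{-t}$, and let $w(t)$ be the mean of $\jb{Du}^{p/2}$ on $\partial B_r$. The dichotomy, together with \eqref{flux}, leads to
\begin{equation}
\label{system}
\mathcal{E}\le C\,w^{\frac{q-p}{p}}\,(-\mathcal{E}'),\qquad |w'|\le C\,\sqrt{-\mathcal{E}'}.
\end{equation}
The second inequality shows that $w^2=o(t)$. When $q\le 3p$, the first one then makes $\mathcal{E}$ decay faster than any power of $t$, and $w$ stays bounded. Logarithmic decay of the energy as a route to planar regularity goes back to Frehse and Seregin \cite{FS}, and is also used in \cite{BF}.

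Before doing this, we have to know that $\mathcal{E}$ is finite. Here we select good circles and use one-dimensional embeddings, an idea introduced in this context by Bella and Sch\"affner \cite{BS,Sc1}. Applied to $Du$ alone, it stops just short of $q=3p$. We reach the endpoint by first estimating the stress, whose integrability was exploited in \cite{CKP,DKK}.

For $q>3p$, the inequalities \eqref{system} have unbounded solutions of power type, and these suggest \eqref{example}. The first component makes the gradient drift to infinity. The second one has a small gradient, but we pair it with a large oscillating stress, so that it supplies the right-hand side of \eqref{flux}. Its profile $z^2/|z|$ is the familiar double-covering map of planar elasticity; compare the one-homogeneous non-variational example of Lacombe and Lamy \cite{LL}. Finally, we prescribe $F$ and $DF$ on the image of $Du$ and extend them, following the general strategy of \cite{SY,MS}. The extension has to preserve both exponents in \eqref{pq}. For this we adapt a formula of Azagra, Le Gruyer and Mudarra \cite{ALM}, and an argument of Kirchheim and Kristensen \cite{KK} on convex envelopes.

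\subsection{Plan of the paper}
Sections \ref{sec:2}--\ref{sec:4} concern the case $q\le 3p$. Section \ref{sec:2} contains the basic properties of weak solutions and the approximation of a minimizer. In Section \ref{sec:3} we prove \eqref{flux} and deduce that the energy is finite, and in Section \ref{sec:4} we prove its decay. Section \ref{sec:5}, which can be read independently, studies the map \eqref{example}. The two parts of the Main Theorem are proved in Section \ref{sec:6}. The extension theorem and two elementary lemmas are in the Appendices.

\section{Preliminaries}
\label{sec:2}

\subsection{Notation}
A dot stands for the Euclidean product of vectors or matrices, and $q'=q/(q-1)$. On a circle $\partial B_r$, we denote by $\nu$ the outer normal and by $\partial_\tau=\nu_1\,\partial_{x_2}-\nu_2\,\partial_{x_1}$ the tangential derivative.

Condition \eqref{pq} becomes weaker as $q$ increases. Therefore {\it in Sections \ref{sec:2}, \ref{sec:3} and \ref{sec:4} we assume that}
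\[
q=3p.
\]
In these sections, constants depend only on $m,p,\lambda,\Lambda$ unless otherwise stated. Subtracting an affine function from $F$ does not change the local minimizers, so we also assume that $F(0)=0$ and $DF(0)=0$. Then $F\ge0$, $DF(\xi)\cdot\xi\ge0$, and
\[
c\,|\xi|^p-C\le F(\xi)\le C\,\jb{\xi}^q,\qquad |DF(\xi)|\le C\,\jb{\xi}^{q-1}.
\]
By convexity, $DF(\xi)\cdot\zeta-F(\zeta)\le DF(\xi)\cdot\xi$ for all $\zeta$. Using the upper bound on $F(\zeta)$ and maximizing in $\zeta$, we find
\begin{equation}
\label{dual}
|DF(\xi)|^{q'}\le C\,\big(1+DF(\xi)\cdot\xi\big).
\end{equation}

\subsection{Weak solutions}
We say that $u$ is a {\it weak solution} in $\Omega$ if $u\in W^{1,q}_{\rm loc}(\Omega;\R^m)$ and its stress $\sigma=DF(Du)\in L^{q'}_{\rm loc}$ satisfies
\begin{equation}
\label{EL}
(\sigma_1)_{x_1}+(\sigma_2)_{x_2}=0
\end{equation}
in the sense of distributions. Any local minimizer which belongs to $W^{1,q}_{\rm loc}$ is a weak solution.

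\begin{lm}[Second derivatives]
\label{lm:second}
Let $u$ be a weak solution in $\Omega$. Then $Du$ and $\sigma$ belong to $W^{1,s}_{\rm loc}$ for every $s<2$. Moreover,
\[
W:=\jb{Du}^{\frac p2}\in W^{1,2}_{\rm loc}(\Omega),\qquad J:=\sum_{k=1}^2D^2F(Du)[Du_{x_k},Du_{x_k}]\in L^1_{\rm loc}(\Omega),
\]
and almost everywhere
\begin{equation}
\label{pointwise}
|\nabla W|^2+\jb{Du}^{p-2}\,|D^2u|^2+\jb{Du}^{2-q}\,|\nabla\sigma|^2\le C\,J.
\end{equation}
\end{lm}
\begin{proof}
Let $\delta_h$ be the difference quotient with step $h$ in the direction $\mathbf{e}_k$. We have $\delta_h\sigma=A_h\,\delta_hDu$, where
\[
A_h(x)=\int_0^1D^2F\big((1-s)\,Du(x)+s\,Du(x+h\,\mathbf{e}_k)\big)\,ds
\]
is symmetric, positive definite, and locally bounded in $L^{q/(q-2)}$ uniformly in $h$. We test the equation $\mathrm{div}\,\delta_h\sigma=0$ with $\eta^2\,\delta_hu$, where $\eta\in C^\infty_0(\Omega)$. The Cauchy--Schwarz inequality for $A_h$ gives
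\begin{equation}
\label{quotient}
\int\eta^2\,\delta_h\sigma\cdot\delta_hDu\,dx\le4\int|A_h|\,|\delta_hu|^2\,|\nabla\eta|^2\,dx.
\end{equation}
The right-hand side stays bounded as $h\to0$, by H\"older's inequality.

The map $V(\xi)=\jb{\xi}^{(p-2)/2}\,\xi$ satisfies $|DV(\xi)|^2\le C\jb{\xi}^{p-2}$. By \eqref{pq} and Jensen's inequality, $|\delta_hV(Du)|^2\le C\,\delta_h\sigma\cdot\delta_hDu$. Hence $V(Du)\in W^{1,2}_{\rm loc}$, and so $V(Du)\in L^s_{\rm loc}$ for every finite $s$. Now $V$ is a diffeomorphism, and $V^{-1}$ and $DF\circ V^{-1}$ are $C^1$ maps whose derivatives grow at most polynomially. The chain rule yields $Du,\sigma\in W^{1,s}_{\rm loc}$ for $s<2$, with $\sigma_{x_k}=D^2F(Du)\,Du_{x_k}$. Fatou's Lemma in \eqref{quotient} gives $J\in L^1_{\rm loc}$. Finally, \eqref{pointwise} follows from \eqref{pq} and from the inequality $|A\zeta|^2\le|A|\,(A\zeta\cdot\zeta)$, valid for symmetric $A\ge0$.
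\end{proof}

\subsection{Regularization scheme}
We use the customary approximation by problems with $q-$growth.

\begin{lm}[Approximation]
\label{lm:approx}
Let $u$ be a local minimizer in $\Omega$ and let $B_1\Subset\Omega$. There exist integrands $F_n$, normalized as above and satisfying \eqref{pq} with constants independent of $n$, and corresponding weak solutions $u^n\in W^{1,q}(B_1;\R^m)$, such that $u^n\rightharpoonup u$ in $W^{1,p}(B_1;\R^m)$.
\end{lm}
\begin{proof}
Let $U^n$ be mollifications of $u$ at scales tending to $0$. We choose $0<\varepsilon_n<1$ such that $\varepsilon_n\int_{B_1}\jb{DU^n}^q\,dx\to0$, and we set
\[
F_n(\xi)=F(\xi)+\varepsilon_n\,\big(\jb{\xi}^q-1\big).
\]
The minimizer $u^n$ of $\int_{B_1}F_n(Dv)\,dx$ among $v\in U^n+W^{1,q}_0(B_1;\R^m)$ is a weak solution for $F_n$. By minimality and Jensen's inequality,
\[
\limsup_{n\to\infty}\int_{B_1}F(Du^n)\,dx\le\limsup_{n\to\infty}\int_{B_1}F_n(DU^n)\,dx\le\int_{B_1}F(Du)\,dx.
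\]
Thus $\{u^n\}$ is bounded in $W^{1,p}$. Any weak limit point lies in $u+W^{1,p}_0$ and, by lower semicontinuity, has energy at most $\mathfrak{F}(u;B_1)$. Since $F$ is strictly convex, it coincides with $u$.
\end{proof}

\section{Caccioppoli inequalities}
\label{sec:3}

\subsection{An inequality on circles}
Given a weak solution and a family of concentric discs $B_r\Subset\Omega$, we set
\[
E(r)=\int_{B_r}J\,dx.
\]
For almost every $r$ we have $E'(r)=\int_{\partial B_r}J\dH$, and the restrictions of $Du$, $\sigma$ and $W$ to $\partial B_r$ are absolutely continuous, with tangential derivatives given by their gradients. We only work with such radii.

\begin{prop}
\label{prop:circle}
Let $u$ be a weak solution. Then \eqref{flux} holds for almost every $r$. In particular,
\begin{equation}
\label{circle1}
E(r)\le C\int_{\partial B_r}|\sigma|\,|D^2u|\dH,
\end{equation}
and
\begin{equation}
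\label{circle2}
E(r)\le C\left(\int_{\partial B_r}|\nabla\sigma|\dH\right)\left(\int_{\partial B_r}|D^2u|\dH\right).
\end{equation}
\end{prop}
\begin{proof}
Let $\eta\ge0$ be Lipschitz with compact support. Testing $\mathrm{div}\,\delta_h\sigma=0$ with $\eta\,\delta_hu$, we get
\[
\int\eta\,\delta_h\sigma\cdot\delta_hDu\,dx=-\sum_{i=1}^2\int\eta_{x_i}\,\delta_h\sigma_i\cdot\delta_hu\,dx.
\]
By Lemma \ref{lm:second}, $\delta_h\sigma\to\sigma_{x_k}$ in $L^{3/2}_{\rm loc}$ and $\delta_hu\to u_{x_k}$ in $L^3_{\rm loc}$. We use Fatou's Lemma on the left and sum over $k$. We then take $\eta$ radial, decreasing linearly from $1$ to $0$ between the radii $r$ and $r+\varepsilon$, and let $\varepsilon\to0$. For almost every $r$, this gives
\[
E(r)\le\sum_{i,k=1}^2\int_{\partial B_r}\nu_i\,(\sigma_i)_{x_k}\cdot u_{x_k}\dH.
\]
By \eqref{EL},
\[
\sum_{i=1}^2\nu_i\,(\sigma_i)_{x_1}=-\partial_\tau\sigma_2,\qquad\sum_{i=1}^2\nu_i\,(\sigma_i)_{x_2}=\partial_\tau\sigma_1,
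\]
which proves \eqref{flux}. An integration by parts along the circle gives \eqref{circle1}. Moreover, the right-hand side of \eqref{flux} is unchanged if we subtract from $Du$ its value at one point of $\partial B_r$. This gives \eqref{circle2}.
\end{proof}

\subsection{Uniform estimates}

\begin{prop}[A priori estimate]
\label{prop:apriori}
Let $u\in W^{1,q}(B_1;\R^m)$ be a weak solution with $\|u\|_{W^{1,p}(B_1)}\le K$. Then $E(1/4)\le C$, where $C=C(m,p,\lambda,\Lambda,K)$.
\end{prop}
\begin{proof}
In this proof, constants may also depend on $K$.
\vskip.2cm\noindent
{\bf Estimate of the stress.} The function $\Psi(r)=\int_{B_r}\sigma\cdot Du\,dx$ is nonnegative and nondecreasing. Testing \eqref{EL} with $u$ times a radial cut-off function, we get for almost every $r$
\[
\Psi(r)=\int_{\partial B_r}(\sigma\,\nu)\cdot u\dH.
\]
By Chebyshev's inequality, there is a set of radii $r\in(1/2,1)$ of measure at least $1/4$ for which $\|u\|_{W^{1,p}(\partial B_r)}\le C$, and thus $\max_{\partial B_r}|u|\le C$. For these radii, H\"older's inequality and \eqref{dual} give
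\[
\Psi(r)\le C\left(\int_{\partial B_r}|\sigma|^{q'}\dH\right)^{\frac1{q'}}\le C\,\big(1+\Psi'(r)\big)^{\frac1{q'}}.
\]
Lemma \ref{lm:ode} yields $\Psi(1/2)\le C$. By \eqref{dual} again, $\int_{B_{1/2}}|\sigma|\,dx\le C$.
\vskip.2cm\noindent
{\bf Estimate of the energy.} By the previous step, there is a set of radii $r\in(1/4,1/2)$ of measure at least $1/8$ for which
\begin{equation}
\label{good}
\int_{\partial B_r}\big(W^2+|\sigma|\big)\dH\le C.
\end{equation}
We fix one of them and write
\[
Z=1+E'(r),\qquad M=\max_{\partial B_r}\,\jb{Du}.
\]
Lemma \ref{lm:interpolation} applied to $W$ with $s=2$, together with \eqref{pointwise}, gives $M^p\le C\,Z^{1/2}$. We next apply the same lemma to $\sigma$ with $s=1$. Since $q=3p$, we obtain
\[
\max_{\partial B_r}|\sigma|^3\le C+C\int_{\partial B_r}|\nabla\sigma|^2\dH\le C\,M^{q-2}\,Z\le C\,Z^{\frac52-\frac1p}.
\]
By \eqref{circle1}, \eqref{pointwise} and \eqref{good}, it follows that
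\[
E(r)^2\le C\,Z\int_{\partial B_r}|\sigma|^2\,\jb{Du}^{2-p}\dH\le C\,Z\,M^{(2-p)_+}\max_{\partial B_r}|\sigma|\le C\,Z^{1+\beta},
\]
where
\[
\beta=\frac56-\frac1{3p}\quad\mbox{ if }p\ge2,\qquad\qquad\beta=\frac13+\frac2{3p}\quad\mbox{ if }1<p<2.
\]
In both cases $\beta<1$. Lemma \ref{lm:ode} with $\vartheta=(1+\beta)/2$ gives the conclusion.
\end{proof}

\begin{coro}
\label{coro:weak}
Every local minimizer of $\mathfrak{F}$ is a weak solution.
\end{coro}
\begin{proof}
The change of variables $u\mapsto u(x_0+R\,\cdot)/R$ preserves local minimizers. It is thus enough to show that $Du\in L^q(B_{1/4})$ when $B_1\Subset\Omega$. Let $u^n$ be as in Lemma \ref{lm:approx}. By Proposition \ref{prop:apriori} and \eqref{pointwise}, the functions $\jb{Du^n}^{p/2}$ are bounded in $W^{1,2}(B_{1/4})$, hence in $L^6(B_{1/4})$. This means that $\{Du^n\}$ is bounded in $L^{3p}(B_{1/4})$, and the bound passes to the weak limit.
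\end{proof}

\section{Decay estimates for the energy for $q\le 3p$}
\label{sec:4}

Let $u$ be a weak solution and let $B_R(x_0)\Subset\Omega$. All the discs in this section are centered at $x_0$. For $t\ge0$ and $r=R\,e^{-t}$, we set
\[
\mathcal{E}(t)=E(r),\qquad\gamma(t)=-\mathcal{E}'(t)=r\int_{\partial B_r}J\dH,\qquad w(t)=\frac1{2\pi r}\int_{\partial B_r}W\dH.
\]
Then $w\ge1$ and $w$ is locally absolutely continuous on $[0,\infty)$. By the Cauchy--Schwarz inequality and \eqref{pointwise}, for almost every $t$ we have
\begin{equation}
\label{length}
\int_{\partial B_r}\sqrt{J}\dH\le\sqrt{2\pi\,\gamma(t)},\qquad|w'(t)|+\max_{\partial B_r}W-\min_{\partial B_r}W\le C\,\sqrt{\gamma(t)}.
\end{equation}

\subsection{Alternatives}

\begin{lm}
\label{lm:alternatives}
There exists $C_1\ge1$ such that, for almost every $t\ge0$, at least one of the following holds:
\begin{itemize}
\item[$(\mathbf{B}_1)$] $\gamma(t)\ge1$;
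\vskip.2cm
\item[$(\mathbf{B}_2)$] $\mathcal{E}(t)\le C_1\,w(t)^2\,\gamma(t)$.
\end{itemize}
\end{lm}
\begin{proof}
Suppose that $\gamma(t)<1$. By \eqref{length}, the oscillation of $W$ on $\partial B_r$ is at most $C$. Since $W\ge1$, we get
\[
\frac{w(t)}{C}\le W\le C\,w(t)\qquad\mbox{ on }\partial B_r.
\]
As $\jb{Du}=W^{2/p}$, inequality \eqref{pointwise} shows that on this circle
\[
|\nabla\sigma|\le C\,w(t)^{\frac{q-2}p}\,\sqrt J,\qquad|D^2u|\le C\,w(t)^{\frac{2-p}p}\,\sqrt J.
\]
We insert these bounds in \eqref{circle2} and use \eqref{length}. Since $(q-p)/p=2$, we obtain $(\mathbf{B}_2)$.
\end{proof}

\subsection{From logarithmic decay to power decay}

\begin{prop}
\label{prop:decay}
There exist $0<\varepsilon_0\le1$ and $C_2\ge1$ with the following property. If $\mathcal{E}(0)\le\varepsilon_0$ and $w(0)\le K$, then for every $t\ge0$
\[
w(t)\le C_2\,K^2\qquad\mbox{ and }\qquad\mathcal{E}(t)\le\exp\left(-\frac t{C_2\,K^4}\right).
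\]
\end{prop}
\begin{proof}
Since $\mathcal{E}\le1\le C_1\,w^2$, both alternatives of Lemma \ref{lm:alternatives} imply
\begin{equation}
\label{diffineq}
\mathcal{E}(t)\le-C_1\,w(t)^2\,\mathcal{E}'(t),\qquad\mbox{ for a.\,e. }t\ge0.
\end{equation}
By \eqref{length}, we have
\begin{equation}
\label{drift}
w(t)\le K+C\int_0^t\sqrt{\gamma}\,ds\le K+C\,\sqrt{\varepsilon_0\,t}.
\end{equation}
We can therefore fix $\varepsilon_0$, independently of $K$, so that
\[
C_1\,w(t)^2\le\frac{t_0+t}3,\qquad\mbox{ where }t_0=6\,C_1\,K^2.
\]
Then \eqref{diffineq} shows that $(t_0+t)^3\,\mathcal{E}(t)$ is nonincreasing. Consequently
\[
\int_0^\infty\sqrt\gamma\,ds\le\sum_{j=0}^\infty\left(\int_j^{j+1}\gamma\,ds\right)^{\frac12}\le\sum_{j=0}^\infty\sqrt{\mathcal{E}(j)}\le\sum_{j=0}^\infty\left(\frac{t_0}{t_0+j}\right)^{\frac32}\le3\,t_0.
\]
The first inequality in \eqref{drift} now gives $w\le C\,K^2$. Inserting this bound in \eqref{diffineq}, we get the exponential decay of $\mathcal{E}$.
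\end{proof}

\section{A singular map for $q>3p$}
\label{sec:5}

In this section $q>3p$, and constants depend only on $p$ and $q$. We set
\[
a=\frac2{q-p},\qquad b=(p-1)\,a,\qquad\kappa=\frac1{1-a-b}.
\]
The assumption $q>3p$ is equivalent to $a+b=a\,p<1$. In particular, $a,b\in(0,1)$ and $\kappa>0$.

\subsection{The map and its stress}
We identify $\R^2$ with $\mathbb{C}$ and $\R^4$ with $\mathbb{C}^2$. The gradient of a map $\varphi=(\varphi^1,\varphi^2)$ is represented by
\[
D\varphi=2\,\big(\varphi^1_z,\ \varphi^2_z,\ \varphi^1_{\bar z},\ \varphi^2_{\bar z}\big)\in\mathbb{C}^4,
\]
and $\mathbb{C}^4$ carries the real scalar product $\xi\cdot\zeta=\mathrm{Re}\sum_{k=0}^3\overline{\xi_k}\,\zeta_k$. This identification of $\R^{4\times2}$ with $\mathbb{C}^4$ multiplies norms by $\sqrt2$, so it only affects the constants in \eqref{pq}.

For $z=e^{-t+i\theta}$ with $t>1$, we define
\[
u(z)=\left(t^a\,z,\ \kappa\,t^{a-1}\,\frac{z^2}{|z|}\right),\qquad v(z)=\left(t^b\,z,\ t^b\,\frac{z^2}{|z|}\right).
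\]
The map $v$ plays the role of a stream function: our candidate for the stress is
\[
\sigma=2\,\big(v^1_z,\ v^2_z,\ -v^1_{\bar z},\ -v^2_{\bar z}\big).
\]
Both $u$ and $v$ belong to $W^{1,s}(B_{1/e})$ for every finite $s$. If $\varphi$ is smooth with compact support, the integrals of $\overline{v^j_z}\,\varphi^j_z$ and of $\overline{v^j_{\bar z}}\,\varphi^j_{\bar z}$ are both equal to that of $-\overline{v^j}\,\varphi^j_{z\bar z}$. By density, we get
\begin{equation}
\label{divfree}
\int\sigma\cdot D\varphi\,dx=0,\qquad\mbox{ for every }\varphi\in W^{1,p}_0(B_{1/e};\mathbb{C}^2).
\end{equation}

A function of the form $\phi=\psi(t)\,|z|\,e^{ij\theta}$ satisfies
\[
2\,\phi_z=\big((1+j)\,\psi-\psi'\big)\,e^{i(j-1)\theta},\qquad2\,\phi_{\bar z}=\big((1-j)\,\psi-\psi'\big)\,e^{i(j+1)\theta}.
\]
Hence, in the variables $(t,\theta)$,
\[
Du=\big(X_k(t)\,e^{ik\theta}\big)_{k=0,\dots,3},\qquad\sigma=\big(Y_k(t)\,e^{ik\theta}\big)_{k=0,\dots,3},
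\]
with the real coefficients
\begin{equation}
\label{XY}
\begin{aligned}
X_0&=2\,t^a-a\,t^{a-1},&\qquad Y_0&=2\,t^b-b\,t^{b-1},\\
X_1&=\kappa\,\big(3\,t^{a-1}+(1-a)\,t^{a-2}\big),&Y_1&=3\,t^b-b\,t^{b-1},\\
X_2&=-a\,t^{a-1},&Y_2&=b\,t^{b-1},\\
X_3&=-\kappa\,\big(t^{a-1}-(1-a)\,t^{a-2}\big),&Y_3&=t^b+b\,t^{b-1}.
\end{aligned}
\end{equation}
Let $T\ge2$ be large. For $t\ge T$, the functions $X_0'$, $X_1$ and $Y_k$ are positive, while $X_2$ and $X_3$ are negative. Moreover,
\begin{equation}
\label{sizes}
\begin{gathered}
c\,t^a\le|Du|\le C\,t^a,\qquad|\partial_tDu|+|\partial_\theta Du|\le C\,t^{a-1},\\
|\sigma|+|\partial_t\sigma|+|\partial_\theta\sigma|\le C\,t^b.
\end{gathered}
\end{equation}
We also have $X_0'(t)\,Y_0'(s)\ge4\,a\,b\,t^{a-1}s^{b-1}$, and $|X_k'(t)\,Y_k'(s)|\le C\,t^{a-2}s^{b-1}$ for $k\ge1$. Thus, for $T$ large,
\begin{equation}
\label{radial}
\sum_{k=0}^3X_k'(t)\,Y_k'(s)\ge2\,a\,b\,t^{a-1}\,s^{b-1},\qquad\mbox{ for all }s,t\ge T.
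\end{equation}

Since $X_0'>0$, $X_0\to+\infty$ and $X_1>0$, the map $(t,\theta)\mapsto Du$ is a proper smooth embedding of $[T,\infty)\times(\R/2\pi\mathbb{Z})$ into $\mathbb{C}^4$. Its image is a closed set $S$. At the point $P=Du(t,\theta)$ of $S$, we define
\[
f(P)=\int_T^t\sum_{k=0}^3Y_k(\rho)\,X_k'(\rho)\,d\rho,\qquad g(P)=\sigma(t,\theta).
\]
These will be the values of $F$ and $DF$. By \eqref{sizes}, we have
\begin{equation}
\label{ggrowth}
|g(P)|\le C\,\jb{P}^{p-1},\qquad P\in S.
\end{equation}

\subsection{A convexity inequality}
The next result is the heart of the construction. Its two terms correspond to the two bounds in \eqref{pq}.

\begin{prop}
\label{prop:convexity}
If $T$ is large enough, there exists $c>0$ such that for all $P,Q\in S$ the quantity
\[
\mathcal{D}(P,Q):=f(P)-f(Q)-g(Q)\cdot(P-Q)
\]
satisfies
\begin{equation}
\label{convexity}
\mathcal{D}(P,Q)\ge c\,N^{p-2}\,|P-Q|^2+c\,N^{2-q}\,|g(P)-g(Q)|^2,\qquad N=\jb{P}+\jb{Q}.
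\end{equation}
\end{prop}
\begin{proof}
Let $P=Du(t,\theta)$ and $Q=Du(s,\omega)$. We write
\[
\mu=\max\{t,s\},\qquad\phi=\theta-\omega,\qquad d=|t-s|+|e^{i\theta}-e^{i\omega}|.
\]
We first prove that
\begin{equation}
\label{claim}
\mathcal{D}(P,Q)\ge c\,\mu^{ap-2}\,d^2.
\end{equation}
Since $g(Q)\cdot P=\sum_kX_k(t)\,Y_k(s)\cos k\phi$, we can split $\mathcal{D}(P,Q)=\mathcal{R}+\mathcal{A}$, where
\[
\mathcal{R}=\int_s^t\!\int_s^\rho\sum_{k=0}^3X_k'(\rho)\,Y_k'(\rho')\,d\rho'\,d\rho,\qquad\mathcal{A}=\sum_{k=1}^3X_k(t)\,Y_k(s)\,(1-\cos k\phi).
\]
{\bf The radial part.} As $a,b<1$, inequality \eqref{radial} shows that the integrand in $\mathcal{R}$ is at least $2\,a\,b\,\mu^{ap-2}$. Whatever the order of $s$ and $t$, we get
\begin{equation}
\label{R}
\mathcal{R}\ge a\,b\,\mu^{ap-2}\,(t-s)^2.
\end{equation}
{\bf The angular part.} We have $1-\cos k\phi\le k^2\,(1-\cos\phi)$, and the products $X_k(t)\,Y_k(s)$ are negative for $k=2,3$. Therefore
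\[
\mathcal{A}\ge\Gamma\,(1-\cos\phi),\qquad\mbox{ where }\ \Gamma=\sum_{k=1}^3k^2\,X_k(t)\,Y_k(s).
\]
When we compute $\Gamma$ from \eqref{XY}, the leading terms of $k=1$ and $k=3$ cancel, and we are left with
\[
\Gamma=t^{a-2}\,s^b\left[12\,\kappa\,(1-a)-(12\,\kappa+4\,a)\,b\,\frac ts+\frac{8\,\kappa\,(1-a)\,b}s\right].
\]
The last term in the bracket is positive. For $t=s$, the first two add up to $12-4\,a\,b>8$. Thus there is $\delta\in(0,1)$, independent of $T$, such that the bracket is at least $1$ whenever $t\le(1+\delta)\,s$. In this case $s\ge\mu/2$, so that $\Gamma\ge\mu^{ap-2}/2$. Together with \eqref{R}, this gives \eqref{claim}.

If instead $t>(1+\delta)\,s$, then $t-s\ge\delta\,\mu/2$ and
\[
\mathcal{R}\ge\frac{a\,b\,\delta^2}4\,\mu^{ap},\qquad\mathcal{A}\ge-C\,t^{a-1}\,s^{b-1}\ge-\frac C{T^2}\,\mu^{ap}.
\]
Since $d\le2\,\mu$, we obtain \eqref{claim} again, provided that $T$ is large.
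\vskip.2cm\noindent
{\bf Conclusion.} By \eqref{sizes}, $N$ is comparable to $\mu^a$, and
\[
|P-Q|\le C\,\mu^{a-1}\,d,\qquad|g(P)-g(Q)|\le C\,\mu^b\,d.
\]
Indeed, these follow from the bounds on the derivatives when $\min\{t,s\}\ge\mu/2$, and from $d\ge\mu/2$ otherwise. Hence
\[
N^{p-2}\,|P-Q|^2\le C\,\mu^{ap-2}\,d^2,\qquad N^{2-q}\,|g(P)-g(Q)|^2\le C\,\mu^{a\,(2p-q)}\,d^2.
\]
Our choice of $a$ gives $a\,(2p-q)=a\,p-2$, so \eqref{convexity} follows from \eqref{claim}.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:6}

\subsection{Case $q\le3p$}
As explained in Section \ref{sec:2}, we may take $q=3p$. Let $u$ be a local minimizer. By Corollary \ref{coro:weak} it is a weak solution, and thus $J\in L^1_{\rm loc}$ and $W\in W^{1,2}_{\rm loc}$.

Fix $\Omega'\Subset\Omega''\Subset\Omega$. By absolute continuity of the integral, there is $R>0$ such that
\[
B_R(x_0)\subset\Omega''\quad\mbox{ and }\quad\int_{B_R(x_0)}J\,dx\le\varepsilon_0,\qquad\mbox{ for every }x_0\in\Omega'.
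\]
By the trace inequality, the mean of $W$ on $\partial B_R(x_0)$ is bounded by some $K$ independent of $x_0\in\Omega'$. Proposition \ref{prop:decay} bounds the means of $W$ on all smaller concentric circles, and so on all smaller concentric discs. Hence $W\le C_2\,K^2$ almost everywhere in $\Omega'$. Since $\Omega'$ is arbitrary, $Du$ is locally bounded in $\Omega$.

By \eqref{pointwise}, $|D^2u|^2$ is now bounded on $\Omega''$ by a multiple of $J$. The second estimate of Proposition \ref{prop:decay} gives $\alpha_0\in(0,1)$ and $L>0$ such that
\[
\int_{B_r(x_0)}|D^2u|^2\,dx\le L\,r^{2\alpha_0},\qquad x_0\in\Omega',\quad0<r\le R.
\]
By Morrey's Dirichlet growth theorem, $Du$ is locally H\"older continuous.

Finally, each derivative $u_{x_k}\in W^{1,2}_{\rm loc}$ solves the linear system $\mathrm{div}(A\,Du_{x_k})=0$, where $A=D^2F(Du)$ is continuous and positive definite. Solutions of such a system are $C^{0,\alpha}_{\rm loc}$ for every $\alpha<1$, and they are $C^{j+1,\alpha}_{\rm loc}$ when $A\in C^{j,\alpha}_{\rm loc}$, see \cite[Chapter 5]{GM}. This proves {\it i)}.\qed

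\subsection{Case $q>3p$}
Let $u$, $\sigma$, $S$, $f$ and $g$ be as in Section \ref{sec:5}, and let $S'$ be the part of $S$ corresponding to $t\ge T+1$. Thanks to \eqref{ggrowth} and Proposition \ref{prop:convexity}, we can apply Theorem \ref{teo:extension} below. We obtain a smooth integrand $F$ which satisfies \eqref{pq}, $|F(\xi)|\le C\,\jb{\xi}^p$, and $DF=g$ on $S'$.

Let $B$ be the disc centered at the origin with radius $e^{-T-1}$. Then $F(Du)\in L^1(B)$ and $DF(Du)=\sigma$ in $B\setminus\{0\}$. By convexity and \eqref{divfree}, for every $\Omega'\Subset B$ and $\varphi\in W^{1,p}_0(\Omega';\R^4)$ we have
\[
\mathfrak{F}(u+\varphi;\Omega')\ge\mathfrak{F}(u;\Omega')+\int_{\Omega'}\sigma\cdot D\varphi\,dx=\mathfrak{F}(u;\Omega').
\]
Thus $u$ is a local minimizer in $B$, while $|Du(z)|\ge c\,(\log(1/|z|))^a$ by \eqref{sizes}. This proves {\it ii)}.\qed

\appendix

\section{An extension theorem}

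The following is a smooth and weighted counterpart of the $C^{1,1}$ convex extension theorem of \cite{ALM}.

\begin{teo}
\label{teo:extension}
Let $1<p\le q$ with $q\ge2$, and let $S\subset\R^n$ be closed and nonempty. Let $f:S\to\R$ and $g:S\to\R^n$ satisfy \eqref{ggrowth} and \eqref{convexity}. Let $S'\subset S$ be a closed set such that, near each point of $S'$, the set $S$ is a smooth submanifold without boundary on which $f$ and $g$ are smooth. Then there exists $F\in C^\infty(\R^n)$ satisfying \eqref{pq}, such that $|F(\xi)|\le C\,\jb{\xi}^p$ on $\R^n$ and $DF=g$ on $S'$.
\end{teo}
\begin{proof}
For $P\in S$ and $s>1$, we set
\[
\ell_P(\xi)=f(P)+g(P)\cdot(\xi-P),\qquad\mathcal{B}_s(\xi,P)=\jb{\xi}^s-\jb{P}^s-s\,\jb{P}^{s-2}\,P\cdot(\xi-P).
\]
We use the standard fact (see \cite{DE}) that, up to constants depending only on $s$ and $n$,
\begin{equation}
\label{bregman}
\mathcal{B}_s(\xi,P)\simeq\big(\jb{\xi}+\jb{P}\big)^{s-2}\,|\xi-P|^2\simeq\Big|\jb{\xi}^{\frac{s-2}2}\,\xi-\jb{P}^{\frac{s-2}2}\,P\Big|^2.
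\end{equation}
In particular, $\mathcal{B}_q(\xi,P)$ controls both $\jb{P}^{q-2}|\xi-P|^2$ and $|\xi-P|^q$. The triangle inequality in the last expression and \eqref{convexity} also give
\begin{equation}
\label{triangle}
\mathcal{B}_p(\xi,Q)\le C\,\mathcal{B}_q(\xi,P)+C\,\mathcal{D}(P,Q).
\end{equation}
{\bf Upper and lower barriers.} We claim that
\[
|g(P)-g(Q)|\,|\xi-P|\le\frac12\,\mathcal{D}(P,Q)+C\,\mathcal{B}_q(\xi,P).
\]
If $\jb{Q}\le2\,\jb{P}$, then $\mathcal{D}(P,Q)\ge c\,\jb{P}^{2-q}\,|g(P)-g(Q)|^2$, and we use Young's inequality with exponent $2$. Otherwise $|P-Q|\ge\jb{Q}/2$. As $(p-1)\,q'\le p$, we then have
\[
\mathcal{D}(P,Q)\ge c\,\jb{Q}^p\ge c\,|g(P)-g(Q)|^{q'},
\]
and we use Young's inequality with exponents $q'$ and $q$. This proves the claim.

Observe that $\ell_P(\xi)-\ell_Q(\xi)=\mathcal{D}(P,Q)+(g(P)-g(Q))\cdot(\xi-P)$. By the claim and \eqref{triangle}, for $\varepsilon>0$ small and $K$ large we get
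\begin{equation}
\label{barrier1}
\ell_Q(\xi)+2\,\varepsilon\,\mathcal{B}_p(\xi,Q)\le\ell_P(\xi)+(K-1)\,\mathcal{B}_q(\xi,P),\qquad\xi\in\R^n,\quad P,Q\in S.
\end{equation}
Next we fix a point $P_0\in S$. By \eqref{ggrowth} and \eqref{convexity},
\[
\ell_Q(\xi)=f(P_0)-\mathcal{D}(P_0,Q)+g(Q)\cdot(\xi-P_0)\le C-c\,\jb{Q}^p+C\,\jb{Q}^{p-1}\,\jb{\xi}.
\]
Moreover, $\mathcal{B}_p(\xi,Q)\le C\,(\jb{\xi}^p+\jb{Q}^p)$. After decreasing $\varepsilon$ and increasing $K$, we thus also have
\begin{equation}
\label{barrier2}
\ell_Q(\xi)+2\,\varepsilon\,\mathcal{B}_p(\xi,Q)\le(K-1)\,\jb{\xi}^p,\qquad\xi\in\R^n,\quad Q\in S.
\end{equation}
{\bf A semiconcave extension.} We define
\[
H(\xi)=\min\Big\{K\,\jb{\xi}^p,\ \inf_{P\in S}\big[\ell_P(\xi)+K\,\mathcal{B}_q(\xi,P)\big]\Big\}-\varepsilon\,\jb{\xi}^p.
\]
For $Q\in S$, the function $L_Q(\xi)=\ell_Q(\xi)+\varepsilon\,\mathcal{B}_p(\xi,Q)-\varepsilon\,\jb{\xi}^p$ is affine. By \eqref{barrier1} and \eqref{barrier2},
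\begin{equation}
\label{support}
H(\xi)\ge L_Q(\xi)+\varepsilon\,\mathcal{B}_p(\xi,Q),\qquad\mbox{ with equality at }\xi=Q.
\end{equation}
In particular, $c\,\jb{\xi}^p-C\le H(\xi)\le K\,\jb{\xi}^p$. Since $H$ is an infimum of smooth functions whose Hessians are at most $C\,\jb{\xi}^{q-2}$, it is locally semiconcave, hence continuous, and
\begin{equation}
\label{semiconcave}
H(\xi+\zeta)+H(\xi-\zeta)-2\,H(\xi)\le C\,\jb{\xi}^{q-2}\,|\zeta|^2,\qquad|\zeta|\le1.
\end{equation}

Let us show that $H$ is smooth near any $Q\in S'$. By \eqref{barrier2}, the term $K\,\jb{\xi}^p$ does not realize the minimum for $\xi$ near $Q$. By \eqref{barrier1}, the function $\Theta(\xi,P)=\ell_P(\xi)+K\,\mathcal{B}_q(\xi,P)$ satisfies
\[
\Theta(\xi,P)\ge\ell_Q(\xi)+\mathcal{B}_q(\xi,P).
\]
This has two consequences. First, $\Theta(\xi,P)\le\Theta(\xi,Q)$ forces $\mathcal{B}_q(\xi,P)\le K\,\mathcal{B}_q(\xi,Q)$, so only points $P$ close to $Q$ matter in the infimum when $\xi$ is close to $Q$. Second, $\Theta(Q,\cdot)$ has a nondegenerate minimum on $S$ at $P=Q$. By the Implicit Function Theorem, for $\xi$ near $Q$ the infimum is attained at a unique point, which depends smoothly on $\xi$. Thus $H$ is smooth near $Q$.
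\vskip.2cm\noindent
{\bf The convex envelope.} Let $G$ be the convex envelope of $H$. Fix $Q\in S'$. By \eqref{support}, $D^2H(Q)$ is positive definite, so $H$ is convex on a ball $\mathcal{U}$ centered at $Q$. Outside $\mathcal{U}$, \eqref{support} gives $H(\zeta)-L_Q(\zeta)\ge c_Q\,(1+|\zeta|)$ for some $c_Q>0$. For $\xi$ close to $Q$, the tangent plane of $H$ at $\xi$ therefore lies below $H$, both inside and outside $\mathcal{U}$. It follows that $G=H$ near $Q$. Hence $G$ is smooth on an open set $O\supset S'$, and
\begin{equation}
\label{gradient}
D\big(G+\varepsilon\,\jb{\cdot}^p\big)=g\qquad\mbox{ on }S'.
\end{equation}

Now take any $\xi\in\R^n$. Since $H$ is continuous and superlinear, Carath\'eodory's Theorem provides a convex combination $\xi=\sum_{i=0}^n\lambda_i\,\xi_i$ with $G(\xi)=\sum_{i=0}^n\lambda_i\,H(\xi_i)$. We may assume that $\lambda_0\ge1/(n+1)$. The two-sided $p-$growth of $H$ then gives $\jb{\xi_0}\le C\,\jb{\xi}$. Moving only the point $\xi_0$ and using \eqref{semiconcave}, we get for $|\zeta|\le1/(n+1)$
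\[
\begin{split}
G(\xi+\zeta)+G(\xi-\zeta)-2\,G(\xi)&\le\lambda_0\Big[H\Big(\xi_0+\frac\zeta{\lambda_0}\Big)+H\Big(\xi_0-\frac\zeta{\lambda_0}\Big)-2\,H(\xi_0)\Big]\\
&\le C\,\jb{\xi}^{q-2}\,|\zeta|^2.
\end{split}
\]
Thus $G\in C^{1,1}_{\rm loc}$ and $0\le D^2G\le C\,\jb{\xi}^{q-2}$ almost everywhere.
\vskip.2cm\noindent
{\bf Smoothing.} Let $\{\chi_j\}$ be a locally finite smooth partition of unity on $\R^n$, such that the support of each $\chi_j$ is compact and is either contained in $O$ or disjoint from $S'$. If it is contained in $O$, we set $G_j=G$. Otherwise, we let $G_j$ be a mollification of $G$ at a scale $\delta_j\le1$. The function $\widetilde G=\sum_j\chi_j\,G_j$ is smooth and coincides with $G$ near $S'$. Since $\sum_j\chi_j=1$, we have
\[
\Big|D^2\widetilde G-\sum_j\chi_j\,D^2G_j\Big|\le\sum_j\Big(2\,|D\chi_j|\,|DG_j-DG|+|D^2\chi_j|\,|G_j-G|\Big).
\]
As $G$ is $C^1$, we can choose the scales $\delta_j$ so small that $|\widetilde G-G|\le1$ and that, at every point, the right-hand side is less than $\varepsilon/2$ times the smallest eigenvalue of $D^2\jb{\cdot}^p$. This eigenvalue is comparable to $\jb{\xi}^{p-2}$. Moreover, $0\le\sum_j\chi_j\,D^2G_j\le C\,\jb{\xi}^{q-2}$. In view of \eqref{gradient}, the function $F=\widetilde G+\varepsilon\,\jb{\cdot}^p$ has all the required properties.
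\end{proof}

\section{Some general tools}

The two results below were used in Proposition \ref{prop:apriori}.

\begin{lm}
\label{lm:ode}
Let $\Psi:[r_0,r_1]\to[0,\infty)$ be nondecreasing and absolutely continuous. Let $0<\vartheta<1$, and suppose that $\Psi\le C_0\,(1+\Psi')^\vartheta$ on a set of measure at least $\delta>0$. Then $\Psi(r_0)\le C(C_0,\vartheta,\delta)$.
\end{lm}
\begin{proof}
We may assume that $\Psi(r_0)\ge2\,C_0$. On the given set we then have $\Psi'\ge1$, and so $2\,\Psi'\ge(\Psi/C_0)^{1/\vartheta}$. The conclusion follows from
\[
\frac\delta{2\,C_0^{1/\vartheta}}\le\int_{r_0}^{r_1}\frac{\Psi'}{\Psi^{1/\vartheta}}\,dr\le\frac\vartheta{1-\vartheta}\,\Psi(r_0)^{1-\frac1\vartheta}.\qedhere
\]
\end{proof}

\begin{lm}
\label{lm:interpolation}
Let $1/4\le r\le1$ and $s\ge1$. Every scalar or vector-valued $\phi\in W^{1,2}(\partial B_r)$ satisfies
\[
\max_{\partial B_r}|\phi|^{s+2}\le C(s)\,\|\phi\|^s_{L^s(\partial B_r)}\Big(\|\phi\|^2_{L^s(\partial B_r)}+\|\partial_\tau\phi\|^2_{L^2(\partial B_r)}\Big).
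\]
\end{lm}
\begin{proof}
The minimum of $|\phi|$ is at most $C\,\|\phi\|_{L^s(\partial B_r)}$. Starting from a minimum point, we integrate the inequality $\big|\partial_\tau|\phi|^{1+s/2}\big|\le(1+s/2)\,|\phi|^{s/2}\,|\partial_\tau\phi|$ along the circle. It remains to apply the Cauchy--Schwarz inequality and to take squares.
\end{proof}

\end{document}
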